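\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Occ}{\mathrm{Occ}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tN}{\widetilde{N}}

\begin{document}

\title{Construction of an Infinite Skew Field whose Multiplicative Group has Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every countable skew field embeds in a skew field $D$ whose multiplicative group is generated by three elements and has Kazhdan's property (T). In particular, in every characteristic there is an infinite skew field in which all non-zero elements are monomials in finitely many generators. The groups $\GL_n(D)$ have property (T) for all $n\geqslant 1$, and $D$ has no non-trivial valuation. The main tool is a small cancellation theory for skew subfields of the ring of $2\times 2$ matrices over a free field.
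\end{abstract}

\section{Introduction}
This paper constructs an infinite skew field whose multiplicative group is finitely generated and, moreover, has Kazhdan's property (T).

A commutative field that is finitely generated as a ring is finite. Whether the same holds for skew fields is an old question, known as Latyshev's problem; see \cite{BB}, \cite{GL} for recent accounts. Akbari and Mahdavi-Hezavehi \cite{AM} showed that the multiplicative group of a non-commutative skew field of finite dimension over its center is never finitely generated. Atkarskaya, Kanel-Belov, Plotkin and Rips \cite{AKPR1} proposed to obtain an infinite-dimensional example from the group algebra of a free group by iterated small cancellation. They carried out the first step, the inversion of one binomial, and later developed a general theory of small cancellation rings \cite{AKPR2}. The recent counterexamples to the Kurosh problem (\cite{OpenAI}, \cite{Khanh}) concern a different condition, finite generation over the center.

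Our final result (Theorem~\ref{main_theorem}) states that \emph{every countable skew field embeds in a skew field $D$ such that $D^*$ is generated by three elements and has property} (T). Finite generation alone answers Latyshev's problem and gives the skew field sought in \cite{AKPR1}. Property (T) is a much stronger requirement. It forbids all valuations on $D$. So $D$ is not a field of skew rational functions, and it can not be studied by taking leading terms.

We keep from \cite{AKPR1} the idea of equating a given element to a long word, but we impose the relations in another way. Let $E$ be a free field, and let $K$ be a skew subfield of the matrix ring $M_2(E)$. The space of columns $V=E^2$ embeds in a skew field containing $K$ and $E$. There the quotients $v^{-1}v'$ of non-zero columns make sense, and they are invariant under $K^*$. Put $y=m_0^{-1}m_1$, where $m_0,m_1$ is the standard basis. If $K$ contains the matrix with columns $v\omega$ and $v'\omega'$, then
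\begin{equation*}
v^{-1}v'=\omega\, y\, \omega'^{-1}.
\end{equation*}
So, to make $v^{-1}v'$ a monomial, we adjoin this matrix to $K$, with long words $\omega,\omega'$. We have to prove that the result is again a skew field. For new free variables $\omega,\omega'$ this is a count of dimensions. For words in the old variables there are two difficulties.
\begin{itemize}
\item
The entries of the matrices of $K$ may generate $E$, so that no word is independent of them.
\item
The count has no room to spare. An error proportional to the dimension, with however small a constant, would destroy it.
\end{itemize}

To deal with the first difficulty we introduce a linear version of an occurrence of a word, and a small cancellation condition saying that long words have few occurrences (Section~\ref{occ_section}). To deal with the second we show that occurrences are paid for by additional linear relations. This gives the Main Lemma, by which the condition survives when matrices are adjoined (Section~\ref{adjoin_section}). We iterate it and describe the resulting multiplicative group in Section~\ref{group_section}. Property (T) comes from infinite regular simplices in Hilbert space (Section~\ref{geometry_section}).

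Several ingredients are borrowed. We use Cohn's free fields (\cite{Cohn1}, \cite{Cohn2}) and Fox derivatives \cite{Fox}. Our dimension counts use a predimension in the manner of Hrushovski \cite{Hru}. The skew field attached to $V$ is a function field of a non-commutative projective line, of the kind studied by Schofield \cite{Sch}, and our stable matrices correspond to stable representations in the sense of King \cite{King}. The combination of relative property (T) with bounded products follows Shalom \cite{Sha}.

\section{Basic definitions}
Fix a countable commutative field $k$. All rings are $k$-algebras, and $\otimes$ means $\otimes_k$. Vector spaces over skew fields are left spaces unless the converse is stated.

We use the following results of Cohn (\cite[Chapters 4, 5]{Cohn1}, \cite[Chapters 2, 7]{Cohn2}). A square matrix of size $n$ is \emph{full} if it is not a product of an $n\times(n-1)$ and an $(n-1)\times n$ matrix.
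\begin{enumerate}
\item[(C1)]
A free ideal ring (fir) embeds in a skew field, its universal field of fractions, which is obtained by universally inverting all full matrices.
\item[(C2)]
The tensor ring of a bimodule over a skew field is a fir. So is the coproduct of two skew fields over a common skew subfield.
\end{enumerate}

Let $L$ be a skew field and $X$ a set of letters. The coproduct $L*_k k\langle X\rangle$ is a tensor ring over $L$. We denote its universal field of fractions by $L(X)$. If $L\subseteq L'$ and $X\subseteq X'$, then $L(X)\subseteq L'(X')$. Indeed, $L'*_k k\langle X'\rangle$ maps to a skew field containing $L'*_L L(X)$, so full matrices over $L*_k k\langle X\rangle$ remain full. The same argument gives $L(X\sqcup X')=L(X)(X')$.

Let $E=L(X)$. For $x\in X$ there is a derivation $\partial_x\colon E\to E\otimes E$ that vanishes on $L$ and on $X\setminus\{x\}$, with $\partial_x x=1\otimes 1$. It extends from the coproduct to $E$ by (C1), applied to the homomorphism $e\mapsto\left(\begin{smallmatrix} e&\partial_xe\\0&e\end{smallmatrix}\right)$.

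We will differentiate linear relations. Let $\varphi\colon\tY\to Y$ be a linear map of $E$-spaces, and let $\{\eta_\mu\}$ be a fixed basis of $\tY$. Put $(e'\otimes e'')\cdot w=e'\otimes e''w$ for $w\in Y$, and define $\partial_x\colon \tY\to E\otimes Y$ by
\begin{equation*}
\partial_x\Big(\sum e_\mu\eta_\mu\Big)=\sum(\partial_xe_\mu)\cdot\varphi(\eta_\mu).
\end{equation*}
Then
\begin{equation}\label{leibniz}
\partial_x(e\tau)=(\partial_xe)\cdot\varphi(\tau)+e\,\partial_x\tau .
\end{equation}
In particular, $\partial_x$ is $E$-linear on $\ker\varphi$.

\begin{lemma}\label{forest}
Let $C\neq0$ be a finite-dimensional $k$-subspace of an $L(X)$-space $Y$. Then
$\sum_{x\in X}\dim_k(C\cap x^{-1}C)\leqslant\dim_kC-1$.
\end{lemma}
\begin{proof}
Take $\tY=E\otimes C$ with a basis from $C$. For $w\in C\cap x^{-1}C$ the element $x\otimes w-1\otimes xw$ lies in $\ker\varphi$. Its derivative with respect to $x$ is $1\otimes w$, and its other derivatives vanish. Hence these elements are $E$-independent when $w$ runs over bases of the spaces $C\cap x^{-1}C$. But $\dim_E\ker\varphi\leqslant\dim_kC-1$.
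\end{proof}

Let $V=E^2$ be the right $E$-space of columns, with the standard basis $m_0,m_1$. For an $E$-space $Y$, the ring $M_2(E)$ acts on the space of columns $Y^2=V\otimes_EY$. We denote the two coordinates by $\pi_0,\pi_1\colon Y^2\to Y$ and read the index of $\pi$ modulo $2$.

\begin{definition}
Let $K$ be a skew subfield of $M_2(E)$ containing the scalar matrices over $k$. By a \emph{$K$-space} we mean a finite-dimensional $K$-subspace of $Y^2$, where $Y$ is some $E$-space.
\end{definition}

\section{Skew subfields of $M_2(E)$ and occurrences of long words}\label{occ_section}

\subsection{When new matrices generate a skew field}
Let $\mathcal{F}$ be a family of matrices from $M_2(E)$. For a $K$-space $N$ put
\begin{equation*}
N[f]=\{u\in N\mid fu\in N\},\qquad
\delta(N)=\dim_KN-\sum_{f\in\mathcal{F}}\dim_kN[f].
\end{equation*}

\begin{proposition}\label{criterion}
Assume $\delta(N)\geqslant1$ for every $K$-space $N\neq0$. Then $K\cup\mathcal{F}$ is contained in a skew subfield of $M_2(E)$. Let $K'$ be the smallest such subfield. Then every finite subset of a $K'$-space of dimension $d$ lies in a $K$-space $N$ with $\delta(N)\leqslant d$.
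\end{proposition}
\begin{proof}
Since $N[f]\cap N'[f]=(N\cap N')[f]$ and $N[f]+N'[f]\subseteq(N+N')[f]$, we have
\begin{equation}\label{submod}
\delta(N+N')+\delta(N\cap N')\leqslant\delta(N)+\delta(N').
\end{equation}
Regard $M_2(E)$ as $Y^2$, where $Y$ is the space of rows. Let $\mathcal{T}$ be the set of $K$-spaces $N\subseteq M_2(E)$ such that $1\in N$ and $\delta(N)=1$. It contains $K$ and all $K+Kf$, $f\in\mathcal{F}$. By \eqref{submod} it is closed under sums. Let $\widehat K$ be the union of its members.

Take $N\in\mathcal{T}$ and a non-zero vector $u$ in any $Y^2$. Put $N_0=\{s\in N\mid su=0\}$. The map $N[f]\to(Nu)[f]$ has kernel $N_0[f]$, so
\begin{equation*}
1\leqslant\delta(Nu)\leqslant\delta(N)-\delta(N_0).
\end{equation*}
Hence $N_0=0$ and $\delta(Nu)=1$. Taking $u\in V$, we see that all non-zero elements of $\widehat K$ are invertible matrices. Let $s\in N$ and $s'\in N'$ be non-zero, where $N,N'\in\mathcal{T}$. Then $s^{-1}\in Ns^{-1}\in\mathcal{T}$. The spaces $Ns'$ and $N'$ both contain $s'$, so $ss'\in Ns'+N'\in\mathcal{T}$ by \eqref{submod}. Thus $\widehat K$ is a skew field.

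Finally, a finite subset of $K'u_1+\ldots+K'u_d$ lies in $Nu_1+\ldots+Nu_d$ for some $N\in\mathcal{T}$. By \eqref{submod}, the value of $\delta$ on this sum is at most $d$.
\end{proof}

\subsection{The small cancellation condition}
From now on $E=L(X)$ is countable, $L$ contains a free field $k(g_j\mid j\in\mathbb{Z})$, and $X$ contains distinguished letters $a_1,a_2,\ldots$. The other letters of $X$, if any, are called \emph{spare}. Put
\begin{equation*}
f_j=\begin{pmatrix}a_j&0\\0&g_j\end{pmatrix}\text{ for even } j,\qquad
f_j=\begin{pmatrix}g_j&0\\0&a_j\end{pmatrix}\text{ for odd } j.
\end{equation*}
If $f_j\in K$, then for every $K$-space $N$ we have
\begin{equation}\label{invariance}
a_j\,\pi_jN\subseteq\pi_jN.
\end{equation}

\begin{definition}
A \emph{block} of length $T$ is a word $\omega=a_{j+T}\cdots a_{j+2}a_{j+1}$. An \emph{occurrence} of $\omega$ in a $K$-space $N\subseteq Y^2$ is a vector $w\in Y$ such that
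\begin{equation*}
w_l:=a_{l-1}\cdots a_{j+1}w\in\pi_lN\qquad\text{for } j+1\leqslant l\leqslant j+T
\end{equation*}
(here $w_{j+1}=w$). The occurrences form a $k$-subspace $\Occ(\omega,N)$ of $Y$. The block $\omega$ is \emph{$\varepsilon$-small for $K$} if $\dim_k\Occ(\omega,N)\leqslant\varepsilon\dim_KN$ for every $K$-space $N$.
\end{definition}

\begin{definition}
A skew subfield $K\subseteq M_2(E)$ is \emph{admissible} if the following holds.
\begin{enumerate}
\item[(A1)]
As a skew field, $K$ is generated by all the $f_j$ and a set of matrices over $L(X_0)$, where $X_0\subseteq X$ contains only finitely many letters $a_j$.
\item[(A2)]
For every $\varepsilon>0$ there is $T$ such that all but finitely many blocks of length $T$ are $\varepsilon$-small for $K$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{start}
The matrices $f_j$ generate an admissible skew field.
\end{proposition}
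\begin{proof}
We use Lemma~\ref{forest} for the free subfield of $E$ on the letters $a_j,g_j$. Let $X^0$ and $X^1$ be the sets of upper left and of lower right entries of the $f_j$. They are disjoint. For a finite-dimensional $k$-subspace $C\subseteq Y$ put
\begin{equation*}
\delta_i(C)=\dim_kC-\sum_{x\in X^i}\dim_k(C\cap x^{-1}C).
\end{equation*}
This number is positive when $C\neq0$. Let $\delta$ correspond to the field $k$ and the family $\{f_j\}$, and let $U\subseteq Y^2$ be a finite-dimensional $k$-subspace. The $f_j$ are diagonal, so
\begin{equation*}
\delta(U)\geqslant\delta_i(\pi_iU)+\delta_{1-i}\big(\pi_{1-i}(U\cap\ker\pi_i)\big),\qquad i=0,1.
\end{equation*}
Hence $\delta(U)\geqslant1$ for $U\neq0$, and by Proposition~\ref{criterion} the $f_j$ generate a skew field $K$. Lemma~\ref{forest} for $C=\pi_0U+\pi_1U$ gives
\begin{equation*}
\dim_k(\pi_0U\cap\pi_1U)\leqslant\delta_0(\pi_0U)+\delta_1(\pi_1U)\leqslant2\delta(U).
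\end{equation*}
Let $N$ be a $K$-space and $I=\pi_0N\cap\pi_1N$. By the last statement of Proposition~\ref{criterion}, $\dim_kI\leqslant2\dim_KN$.

Let $w$ be an occurrence of $\omega=a_{j+T}\cdots a_{j+1}$ in $N$. By \eqref{invariance}, $w_l\in I$ for $l\geqslant j+2$. So $w_l\in I\cap a_l^{-1}I$ for $T-2$ values of $l$. Lemma~\ref{forest} now gives $(T-2)\dim_k\Occ(\omega,N)\leqslant2\dim_KN$, which proves (A2).
\end{proof}

The definition bounds occurrences by the dimension. The next lemma bounds them by the number of relations.

\begin{lemma}\label{localization}
Let $\omega$ be $\varepsilon$-small for $K$, where $n\varepsilon\leqslant\frac12$. Let $\tY=\bigoplus Y_\lambda$ and $\tN=\bigoplus N_\lambda$ be finite direct sums, where $N_\lambda\subseteq Y_\lambda^2$ are $K$-spaces of dimension at most $n$. Let $R\subseteq\tY$ be an $E$-subspace of dimension $\Delta$, and let $N'$ be the image of $\tN$ in $(\tY/R)^2$. Then $\dim_k\Occ(\omega,N')\leqslant2n\varepsilon\Delta$.
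\end{lemma}
\begin{proof}
Put $r=\dim_k\Occ(\omega,N')$, and let $Z\subseteq\tY$ be the preimage of the $E$-span of the occurrences. Since $\dim_EZ\leqslant r+\Delta$, the projection onto some sum $Y_*$ of at most $r+\Delta$ summands is injective on $Z$. Let $R_*$ be the projection of $R$. The induced map $\tY/R\to Y_*/R_*$ is injective on $Z/R$. It sends $N'$ to a $K$-space of dimension at most $n(r+\Delta)$, and it sends occurrences to occurrences. Hence $r\leqslant n\varepsilon(r+\Delta)$.
\end{proof}

\section{Adjoining matrices with prescribed columns}\label{adjoin_section}

\subsection{Stable matrices and frames}
Let $A$ be an $n\times n$ matrix with entries in $V$, and let $\xi\in Y^n$ be a column. Then $A\xi$ is a column of vectors $A_i\xi=\sum_jA_{ij}\xi_j\in Y^2$. We write $\rk_E\,\xi$ and $\rk_KA\xi$ for the dimensions of the spans of the entries.

\begin{definition}
The matrix $A$ is \emph{stable} for $K$ if $\rk_KA\xi\geqslant\rk_E\,\xi$ for all $Y$ and $\xi$, with strict inequality whenever $0<\rk_E\,\xi<n$.

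A \emph{frame} of size $n$ is a stable $n\times n$ matrix $A$ together with $v_1,\ldots,v_n\in V$ such that the map $(\xi,\xi')\mapsto(A_i\xi+v_i\xi'_i)_{i=1}^n$ is given by an invertible $2n\times2n$ matrix over $E$.
\end{definition}

Every non-zero vector is a stable $1\times1$ matrix, and a frame of size $1$ is a basis of $V$.

\begin{lemma}\label{frames}
Every stable matrix can be completed to a frame with all $v_i\in\{m_0,m_1\}$.
\end{lemma}
\begin{proof}
Each $A_i$ consists of two rows $\pi_0A_i,\pi_1A_i\in E^n$. For a set $I$ of indices, let $Y$ be the quotient of $E^n$ by the rows with $i\in I$, and let $\xi$ be the image of the standard basis. Then $\dim_EY=\rk_E\,\xi\leqslant\rk_KA\xi\leqslant n-|I|$. So these rows span a space of dimension at least $|I|$. By Rado's theorem on independent transversals \cite{Rado}, one can choose independent rows $\pi_{\iota(i)}A_i$, $i=1,\ldots,n$. Take $v_i=m_{1-\iota(i)}$.
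\end{proof}

Given a frame and $2n$ \emph{coefficients} $x_1,\ldots,x_n,x'_1,\ldots,x'_n\in E$, we define $\kappa_1,\ldots,\kappa_n\in M_2(E)$ by their columns:
\begin{equation}\label{kappa}
\kappa_im_0=\sum_jA_{ij}x_j,\qquad \kappa_im_1=v_ix'_i.
\end{equation}

For the rest of this section we fix an admissible skew field $K$, a set $X_0$ as in (A1), and a possibly infinite family of frames of sizes at most $n$ with coordinates in $E_0=L(X_0)$. We also fix coefficients for all these frames, subject to the following conditions.
\begin{enumerate}
\item[(B1)]
Every coefficient is a spare letter or a block that is $\frac{1}{8n^3}$-small for $K$. At most $2n$ coefficients are blocks.
\item[(B2)]
The letters of the coefficients lie outside $X_0$, and no letter is used twice.
\end{enumerate}
Let $\Omega$ be the set of all the coefficients.

\subsection{Independence of the relations given by the coefficients}
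For a $K$-space $N\subseteq Y^2$, let $\langle N\rangle\subseteq Y$ be the $E_0$-span of the coordinates of its vectors. A \emph{piece} is the $K$-span of the entries of a column $A\xi$, where $A$ is a stable matrix of size at most $n$ with coordinates in $E_0$.

\begin{proposition}[Independence]\label{independence}
Let $N\neq0$ be a $K$-space, and let $P\subseteq N$ be a sum of pieces. Then there is $\Delta\geqslant0$ such that
\begin{equation}\label{count}
\sum_{x\in\Omega}\dim_k\big(\langle N\rangle\cap x^{-1}\langle N\rangle\big)\leqslant2\dim_KN-\dim_KP-1-\frac{\Delta}{2n},
\end{equation}
and for every $\varepsilon$-small block $\omega$ with $n\varepsilon\leqslant\frac12$
\begin{equation}\label{occ_bound}
\dim_k\Occ(\omega,N)\leqslant2n\varepsilon\Delta.
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1.} We cover $N$ by a direct sum. Write $P=P_1+\ldots+P_s$, where each piece $P_\lambda$ increases the dimension of the sum by some $d_\lambda\geqslant1$. If $P_\lambda$ comes from $A\xi$ with $A$ of size $n_\lambda$, let $Y_\lambda$ be an $E$-space with a basis $\eta=(\eta_1,\ldots,\eta_{n_\lambda})$, written as a column, and put
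\begin{equation*}
N_\lambda=\sum_iKA_i\eta,\qquad\varphi(\eta)=\xi.
\end{equation*}
Next choose a basis of $N$ modulo $P$. For each of its vectors $u$, take one more space $Y_\lambda$ with a basis $\eta=(\eta_1,\eta_2)$, and put $N_\lambda=K\eta$, $\varphi(\eta)=u$.

We obtain $\varphi\colon\tY=\bigoplus Y_\lambda\to Y$, which maps $\tN=\bigoplus N_\lambda$ onto $N$. With $q=\sum_{\lambda\leqslant s}(n_\lambda-d_\lambda)$ we have
\begin{equation}\label{dimY}
\dim_E\tY=2\dim_KN-\dim_KP+q.
\end{equation}

\textbf{Step 2.} We define $\Delta$. For a letter $x\notin X_0$ put $C_x=\pi_jN$ if $x=a_j$, and $C_x=0$ if $x$ is spare. We claim that
\begin{equation}\label{derivative}
\partial_x\langle\tN\rangle\subseteq E\otimes C_x.
\end{equation}
Consider the matrices $\kappa\in K$ such that $(\partial_x\kappa)\cdot N\subseteq(E\otimes C_x)^2$. They form a skew subfield, because
\begin{equation*}
\partial_x(\kappa\kappa')=(\partial_x\kappa)\kappa'+\kappa\,\partial_x\kappa',\qquad
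\partial_x(\kappa^{-1})=-\kappa^{-1}(\partial_x\kappa)\kappa^{-1}.
\end{equation*}
This subfield contains the generators from (A1), so it is $K$. The space $\tN$ is spanned over $K$ by vectors whose coordinates are $E_0$-combinations of the basis of $\tY$ and so have derivative zero. Now \eqref{derivative} follows from \eqref{leibniz}.

Put
\begin{equation*}
R=\{\rho\in\ker\varphi\mid\partial_x\rho\in E\otimes C_x\text{ for all letters }x\notin X_0\}.
\end{equation*}
This is an $E$-subspace, and by \eqref{derivative} it contains $\langle\tN\rangle\cap\ker\varphi$. Let $\Delta=\dim_ER$.

\textbf{Step 3.} We prove \eqref{occ_bound}. Let $N'$ be the image of $\tN$ in $(\tY/R)^2$. The map induced by $\varphi$ is injective on $\langle N'\rangle$. Given an occurrence $w$ of $\omega$ in $N$, lift every $w_l$ to $w'_l\in\pi_lN'$. By \eqref{invariance}, both $a_lw'_l$ and $w'_{l+1}$ lie in $\langle N'\rangle$. They have the same image, so they are equal. Thus $w$ lifts to an occurrence in $N'$, and Lemma~\ref{localization} applies.

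\textbf{Step 4.} We show that
\begin{equation}\label{q_bound}
q\leqslant\Big(1-\frac1n\Big)\Delta.
\end{equation}
Let $\Theta_\lambda$ be the projection of $R\cap(Y_1\oplus\ldots\oplus Y_\lambda)$ to $Y_\lambda$. Then $\sum_{\lambda\leqslant s}\dim_E\Theta_\lambda\leqslant\Delta$. Suppose $d_\lambda<n_\lambda$. If $u\in N_\lambda$ and $\varphi(u)\in P_1+\ldots+P_{\lambda-1}$, then $\varphi(u-u')=0$ for some $u'\in N_1\oplus\ldots\oplus N_{\lambda-1}$. The coordinates of $u-u'$ lie in $R$, so those of $u$ lie in $\Theta_\lambda$.

Therefore the image $\bar\eta$ of $\eta$ modulo $\Theta_\lambda$ satisfies $\rk_KA\bar\eta\leqslant d_\lambda$. Since $1\leqslant d_\lambda<n_\lambda$, stability gives $\rk_E\,\bar\eta\leqslant d_\lambda-1$, that is, $\dim_E\Theta_\lambda\geqslant n_\lambda-d_\lambda+1$. As $n_\lambda-d_\lambda\leqslant n-1$, we get $n_\lambda-d_\lambda\leqslant(1-\frac1n)\dim_E\Theta_\lambda$. Summation gives \eqref{q_bound}.

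\textbf{Step 5.} We prove \eqref{count}. For $x\in\Omega$ put $O_x=\Occ(x,N)$ if $x$ is a block, and $O_x=0$ otherwise. By (B1) and \eqref{occ_bound},
\begin{equation*}
\sum_{x\in\Omega}\dim_kO_x\leqslant 2n\cdot\frac{2n\Delta}{8n^3}=\frac{\Delta}{2n}.
\end{equation*}
In $\langle N\rangle\cap x^{-1}\langle N\rangle$ choose a maximal family $w_{x,\nu}$ that is $k$-independent modulo $O_x$. Lift $w_{x,\nu}$ and $xw_{x,\nu}$ to $\tau,\tau'\in\langle\tN\rangle$, and put $\rho_{x,\nu}=x\tau-\tau'\in\ker\varphi$. We claim that all the $\rho_{x,\nu}$ are $E$-independent modulo $R$.

Assume $\sum e_{x,\nu}\rho_{x,\nu}\in R$. Fix $x\in\Omega$ and a letter $a$ of $x$, and write $x=x''ax'$. By (B2), \eqref{leibniz} and \eqref{derivative}, the derivation $\partial_a$ gives
\begin{equation*}
\sum_\nu e_{x,\nu}x''\otimes x'w_{x,\nu}\in E\otimes C_a,
\quad\text{hence}\quad
\sum_\nu e_{x,\nu}\otimes w_{x,\nu}\in E\otimes x'^{-1}C_a.
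\end{equation*}
The intersection of the spaces $x'^{-1}C_a$ over all the letters $a$ of $x$ is exactly $O_x$. So all $e_{x,\nu}$ vanish, as claimed.

Therefore the left side of \eqref{count} is at most $\dim_E\ker\varphi-\Delta+\frac{\Delta}{2n}$. Since $N\neq0$, we have $\dim_E\ker\varphi\leqslant\dim_E\tY-1$. It remains to use \eqref{dimY} and \eqref{q_bound}.
\end{proof}

\subsection{The small cancellation condition is preserved}

\begin{lemma}[\textbf{Main Lemma}]\label{main_lemma}
Under conditions \textup{(B1)} and \textup{(B2)}, the skew field $K$ and the matrices \eqref{kappa} of all the frames generate an admissible skew subfield of $M_2(E)$.
\end{lemma}
\begin{proof}
Index the frames by $\alpha$, and let $n_\alpha$ be their sizes. Let $\delta$ correspond to $K$ and the family $\{\kappa_{\alpha,i}\}$. Take a $K$-space $N\neq0$. Choose finite-dimensional $k$-subspaces $W_{\alpha,i}\subseteq N[\kappa_{\alpha,i}]$, almost all zero, and put
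\begin{equation*}
\delta^\circ=\dim_KN-\sum_{\alpha,i}\dim_kW_{\alpha,i},\qquad
W_\alpha=\sum_iW_{\alpha,i},\qquad
N^+=N+\sum_{\alpha,i}K\kappa_{\alpha,i}W_\alpha .
\end{equation*}
Each summand adds at most $\dim_kW_\alpha-\dim_kW_{\alpha,i}$ to the dimension of $N$. Hence
\begin{equation}\label{saturation}
\dim_KN^+-\sum_\alpha n_\alpha\dim_kW_\alpha\leqslant\delta^\circ.
\end{equation}
For $u\in W_\alpha$ we have $\kappa_{\alpha,i}u=\sum_jA_{ij}x_j\pi_0u+v_ix'_i\pi_1u$. The $2n_\alpha\times2n_\alpha$ matrix of the frame is invertible over $E_0$. So every $x_i\pi_0u$ and every $x'_i\pi_1u$ is an $E_0$-combination of the coordinates of $\kappa_{\alpha,1}u,\ldots,\kappa_{\alpha,n_\alpha}u$.

Vectors with a zero coordinate must be counted separately. Put $W^0_\alpha=W_\alpha\cap\ker\pi_1$, $W^1_\alpha=W_\alpha\cap\ker\pi_0$, and
\begin{equation*}
\sigma=\sum_\alpha n_\alpha(\dim_kW^0_\alpha+\dim_kW^1_\alpha).
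\end{equation*}
Let $P\subseteq N^+$ be the $K$-span of all the spaces $W^0_\alpha$, $W^1_\alpha$ and their images under the corresponding $\kappa_{\alpha,i}$. It is a sum of pieces, which come from the matrices $m_0$, $m_1$, $A$ and $v_i$.

If $P\neq0$, apply \eqref{count} to the pair $P\subseteq P$. A coefficient $x_i$ contributes at least $\dim_kW^0_\alpha$ to the left side, and a coefficient $x'_i$ at least $\dim_kW^1_\alpha$. So $\sigma\leqslant\dim_KP$. This also holds if $P=0$.

Now apply \eqref{count} to the pair $P\subseteq N^+$. This time $x_i$ contributes at least $\dim_k\pi_0W_\alpha=\dim_kW_\alpha-\dim_kW^1_\alpha$, and similarly for $x'_i$. We obtain
\begin{equation*}
2\sum_\alpha n_\alpha\dim_kW_\alpha-\sigma\leqslant2\dim_KN^+-\dim_KP-1-\frac{\Delta}{2n}.
\end{equation*}
Together with $\sigma\leqslant\dim_KP$ and \eqref{saturation}, this gives
\begin{equation*}
2\delta^\circ\geqslant1+\frac{\Delta}{2n}.
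\end{equation*}
The subspaces $W_{\alpha,i}$ were arbitrary, so $\delta(N)\geqslant1$. By Proposition~\ref{criterion}, we get a skew field $K'$. It satisfies (A1), since only finitely many blocks were used.

We may now take $W_{\alpha,i}=N[\kappa_{\alpha,i}]$, so that $\Delta\leqslant4n\delta(N)$. Let $\omega$ be $\varepsilon$-small for $K$, where $n\varepsilon\leqslant\frac12$. By \eqref{occ_bound},
\begin{equation*}
\dim_k\Occ(\omega,N)\leqslant\dim_k\Occ(\omega,N^+)\leqslant8n^2\varepsilon\,\delta(N).
\end{equation*}
Finitely many occurrences in a $K'$-space involve only finitely many of its vectors. So, by the last statement of Proposition~\ref{criterion}, $\omega$ is $8n^2\varepsilon$-small for $K'$. This proves (A2).
\end{proof}

\section{Description of the skew field $D$ and of its multiplicative group}\label{group_section}

\subsection{The iteration}

\begin{proposition}\label{iteration}
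Every admissible skew field is contained in a skew subfield $K\subseteq M_2(E)$ with the following properties.
\begin{enumerate}
\item[$(1)$]
For every basis $v,v'$ of $V$ there are blocks $\omega,\omega'$ and $\kappa\in K$ such that $\kappa m_0=v\omega$ and $\kappa m_1=v'\omega'$.
\item[$(2)$]
For every $n\times n$ matrix $A$ over $V$ there are $B\in\GL_n(K)$ and $Q\in\GL_n(E)$ such that $BAQ$ is upper triangular.
\end{enumerate}
\end{proposition}
\begin{proof}
Enumerate all the bases of $V$ and all the square matrices over $V$ of size at least $2$. We treat them one by one and build an increasing chain of admissible skew fields. A matrix that is not stable for the current skew field is skipped. Otherwise we have a frame, by Lemma~\ref{frames}. Add finitely many letters to $X_0$ so that the frame has coordinates in $L(X_0)$. By (A2), we can choose blocks satisfying (B1) and (B2) as its coefficients. Apply Lemma~\ref{main_lemma}. Let $K$ be the union of the chain. Then (1) holds.

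No matrix $A$ of size $n\geqslant2$ is stable for $K$. Indeed, a non-stable matrix remains non-stable when the skew field grows. If $A$ was not skipped, take $Y=E$ and $\xi=(x_1,\ldots,x_n)$. Then $A_i\xi=\kappa_im_0$ by \eqref{kappa}, so $\rk_KA\xi=\rk_E\,\xi=1$.

So there is $\xi$ with $r=\rk_E\,\xi$ such that $0<r<n$ and $\rk_KA\xi\leqslant r$. (If stability fails with $r=n$, factor $Y$ by the line $E\xi_1$.) Choose $Q$ so that the last $n-r$ entries of $Q^{-1}\xi$ vanish, and $B$ so that the last $n-r$ entries of $BA\xi$ vanish. The first $r$ entries of $Q^{-1}\xi$ are independent. Hence the lower left $(n-r)\times r$ block of $BAQ$ is zero, and (2) follows by induction on $n$.
\end{proof}

\subsection{Every non-zero element is a monomial}
Let $K$ be as in Proposition~\ref{iteration}. By (C1) and (C2), there is a skew field $M$ containing both $K$ and $E$, and the tensor ring of the $M$-bimodule $M\otimes_KV\otimes_EM$ embeds in a skew field $\U$. So $K$, $E$ and $V$ lie in $\U$, and multiplication in $\U$ extends the actions of $K$ and $E$ on $V$. Put $y=m_0^{-1}m_1$. Since $y=(\kappa m_0)^{-1}(\kappa m_1)$ for $\kappa\in K^*$, we have, for $x,x'\in E$,
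\begin{equation}\label{relation}
\kappa m_0=vx,\quad\kappa m_1=v'x'\quad\Longrightarrow\quad v^{-1}v'=x\,y\,x'^{-1}.
\end{equation}

\begin{theorem}\label{monomials}
Let $D\subseteq\U$ be the skew subfield generated by $E$ and $y$. Then the group $D^*$ is generated by $y$ and the elements $g_j$.
\end{theorem}
\begin{proof}
Let $G$ be the group generated by these elements. Relation \eqref{relation} for $f_j$ gives $a_j=y^{\pm1}g_jy^{\mp1}$, so $G$ contains all blocks. By \eqref{relation} and Proposition~\ref{iteration}(1), it contains $v^{-1}v'$ for every basis $v,v'$. In particular, $G$ contains $ye=m_0^{-1}(m_1e)$ for $e\in E^*$, so $E^*\subseteq G$. Thus $v^{-1}v'\in G$ for all non-zero $v,v'\in V$.

For a finite-dimensional $E$-subspace $Z\neq0$ of $\U$, let $r(Z)$ be the $K$-dimension of the kernel of the multiplication $V\otimes_EZ\to\U$. We claim that $r(Z)\leqslant\dim_EZ-1$. Otherwise a basis $\zeta$ of $Z$ satisfies $A\zeta=0$ in $\U$, where $A$ is a square matrix over $V$ with $K$-independent rows. By Proposition~\ref{iteration}(2), we may assume that $A$ is upper triangular. Then its last row gives a zero divisor in $\U$, a contradiction.

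Call $Z$ \emph{tight} if $r(Z)=\dim_EZ-1$. We have $r(Z+Z')+r(Z\cap Z')\geqslant r(Z)+r(Z')$. So the sum of two tight spaces with non-zero intersection is tight. If $Z$ is tight and $u\in\U^*$, then $Zu$ is tight. Let $D'$ be the union of the tight spaces containing $1$. For non-zero $u\in Z$, $u'\in Z'$ in two such spaces we have
\begin{equation*}
u+u'\in Z+Z',\qquad uu'\in Zu'+Z',\qquad u^{-1}\in Zu^{-1}.
\end{equation*}
Hence $D'$ is a skew field. The space $E+Ey$ is tight because $m_0y=m_1$. So $D\subseteq D'$.

It remains to show that $z'z^{-1}\in G$ for any non-zero elements $z,z'$ of a tight space $Z$. This is clear if they are proportional. Let $\dim_EZ=n+1$. If $n=1$ and $z,z'$ is a basis, there is a relation $vz=v'z'$ with $v,v'\neq0$, and $z'z^{-1}=v'^{-1}v\in G$.

Let $n\geqslant2$. Complete $z$ to a basis by a column $\zeta$, and write $n$ independent relations as $A\zeta+A'z=0$. We may assume that $A$ is upper triangular. Then the last $n-1$ relations do not involve $\zeta_1$, so $z$ lies in a tight hyperplane of $Z$. The same holds for $z'$. The two hyperplanes have a common element $z''\neq0$. By induction, $z'z''^{-1}$ and $z''z^{-1}$ belong to $G$.
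\end{proof}

\section{Geometry of the actions of $D^*$ on Hilbert spaces}\label{geometry_section}
In this section an \emph{action} is an action by affine isometries on a real Hilbert space. A countable group has property (T) if and only if each of its actions has a fixed point, and a group with a bounded orbit has a fixed point (\cite[Theorem 2.12.4, Proposition 2.2.9]{BHV}). Call a subset of a group \emph{bounded} if, in every action of the group, it moves any given point by a bounded distance. A product of finitely many bounded subsets is bounded.

\subsection{Making a multiplicative group bounded}

\begin{lemma}\label{envelope}
Every countable skew field $L_1$ is contained in a countable skew field $L_2$ such that $L_1^*$ is bounded in $L_2^*$.
\end{lemma}
\begin{proof}
Let $F\subseteq\mathrm{SL}_2(\mathbb{Z})$ be a free subgroup of finite index and $\Gamma=\mathbb{Z}^2\rtimes F$. The pair $(\Gamma,\mathbb{Z}^2)$ has relative property (T) \cite{Burger}, so $\mathbb{Z}^2$ is bounded in $\Gamma$ \cite{Jol}.

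Write $L_1^*=\{e_n\mid n\in\mathbb{Z}^2\}$ and put $L'=L_1(z_n\mid n\in\mathbb{Z}^2)$. The elements $z'_n=e_nz_n$ form another system of free generators over $L_1$. The affine action of $\Gamma$ on $\mathbb{Z}^2$ gives two homomorphisms $\Gamma\to\mathrm{Aut}(L')$. The first permutes the $z_n$, and the second permutes the $z'_n$.

Each of the two skew group rings $L'[\Gamma]$ embeds in a skew field: take the Ore field of fractions of $L'[\mathbb{Z}^2]$, and then skew Malcev--Neumann series over the ordered group $F$ (\cite[Chapter 2]{Cohn1}). Amalgamate these two skew fields over $L'$ by (C1) and (C2). Let $L_2$ be generated by $L'$ and the two copies of $\Gamma$. If $\tau_n,\tau'_n$ denote the translations in the two copies, then
\begin{equation*}
e_n=z'_nz_n^{-1}=\tau'_nz'_0\tau_n'^{-1}\,\tau_nz_0^{-1}\tau_n^{-1}.
\end{equation*}
So $L_1^*$ lies in a product of six bounded sets.
\end{proof}

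\subsection{The choice of the initial skew field}\label{choice}
Let $S$ be a countable skew field, and let $k$ be its prime field. Let $L$ be the field of skew rational functions in $b$ over $S(g_j\mid j\in\mathbb{Z})$, where $b$ commutes with $S$ and $bg_jb^{-1}=g_{j+1}$. Put $c=g_0$. Let $X$ consist of the $a_j$ and a countably infinite set $X_{\mathrm{sp}}$ of spare letters.

We start with the skew field of Proposition~\ref{start} and enlarge it three times by Lemma~\ref{main_lemma}. In these three steps all the coefficients are spare letters that have not been used before.

\medskip
\textbf{Step 1.} Use the frame $m_1,m_0$. We obtain a matrix with the first column $m_1s$, where $s$ is a spare letter.

\medskip
\textbf{Step 2.} Take two unused spare letters $t,t'$. For each $e\in\{t,tb,tc,ts\}$ consider
\begin{equation*}
A=\begin{pmatrix}m_0&m_1\\m_0t'&m_1e\end{pmatrix},\qquad A_1\xi=\xi,\quad A_2\xi=\mathrm{diag}(t',e)\,\xi .
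\end{equation*}
Let $\kappa=(\kappa_{ij})_{i,j=0,1}$ belong to the current skew field $K$. Its entries do not involve $t$ and $t'$. Therefore $e\neq\kappa_{11}$ and $t'\neq\kappa_{00}+\kappa_{01}(e-\kappa_{11})^{-1}\kappa_{10}$. This means that $\mathrm{diag}(t',e)-\kappa$ is invertible. Hence $\rk_KA\xi=2$ for all $\xi\neq0$, and $A$ is stable.

Complete these four matrices to frames, add $t,t'$ to $X_0$, and use the four frames simultaneously. For each of the four elements $e$ we obtain two matrices with lower left entries $x$ and $ex$, where $x$ is a spare letter.

\medskip
\textbf{Step 3.} Let $E_1$ be the skew field generated by $L$, $a_2$ and the finitely many spare letters used so far. Use simultaneously all the bases $v,v'$ of $V$ with coordinates in $E_1$. For each of them we obtain a matrix with columns $vh$, $v'h'$, where $h,h'$ are spare letters.

\medskip
\textbf{Step 4.} Apply Lemma~\ref{envelope} to $L_1=L(X_{\mathrm{sp}})$, and replace $E=L_1(a_1,a_2,\ldots)$ by the larger skew field $L_2(a_1,a_2,\ldots)$. The skew field obtained in Step 3 remains admissible. Indeed, (A1) is clear, and (A2) holds because a space over the new $E$ is a space over the old one. Enlarge it to $K$ by Proposition~\ref{iteration}, and let $D$ be the skew field of Theorem~\ref{monomials}.

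\subsection{Regular simplices and the fixed point}

\begin{theorem}\label{main_theorem}
Every countable skew field $S$ embeds in an infinite skew field $D$ such that the group $D^*$ is generated by three elements and has Kazhdan's property \textup{(T)}.
\end{theorem}
\begin{proof}
Take $D$ from Section~\ref{choice}. Since $g_j=b^jcb^{-j}$, Theorem~\ref{monomials} shows that $D^*$ is generated by $b,c,y$. Consider an action of $D^*$. By Step 4, the subgroup $H=L_1^*$ fixes a point $o$. By Step 3 and \eqref{relation}, $v^{-1}v'\in HyH$ for every basis $v,v'$ with coordinates in $E_1$. So all these quotients move $o$ by the same distance $\|yo-o\|$.

A sequence of points $p_i$ with equal pairwise distances converges weakly. Indeed, it is bounded, and for each $j$ the scalar product $(p_i-p_1,p_j-p_1)$ is constant for $i>j$. Affine isometries preserve weak limits. We consider two kinds of such sequences.
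\begin{enumerate}
\item
Let $v_i\in E_1^2$ be pairwise non-proportional, and put $\gamma_i=m_0^{-1}v_i$. Then $\gamma_i^{-1}\gamma_j=v_i^{-1}v_j$. So the points $\gamma_io$ are equidistant. Let $p$ be their weak limit.
\item
Let $\lambda_i\in E_1$ be pairwise distinct, and put $\gamma_i=(y+\lambda_i)^{-1}$. For $i\neq j$,
\begin{equation}\label{dual}
\gamma_i^{-1}\gamma_j=(y+\lambda_i)(y+\lambda_j)^{-1}=v^{-1}(v+m_0),
\end{equation}
where $v=(m_1+m_0\lambda_j)(\lambda_i-\lambda_j)^{-1}$. The pair $v,v+m_0$ is a basis. So the points $\gamma_io$ are equidistant. Let $q$ be their weak limit.
\end{enumerate}
Any two sequences of the same kind have subsequences that can be interlaced into one sequence of this kind. Hence $p$ and $q$ do not depend on the choice of the sequences.

Let $\kappa\in K^*$ have entries in $E_1$. The element $m_0^{-1}\kappa m_0$ takes $m_0^{-1}v_i$ to $m_0^{-1}\kappa v_i$. Therefore
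\begin{equation}\label{fix_p}
(m_0^{-1}\kappa m_0)\,p=p.
\end{equation}
Suppose in addition that $\kappa m_0=m_0e_0+m_1e$ with $e\neq0$. The matrices $\kappa+f_2^i$, $i\geqslant1$, lie in $K^*$ and have entries in $E_1$. Put $v_i=(\kappa+f_2^i)^{-1}m_0$ and $\lambda_i=(e_0+a_2^i)e^{-1}$. Then $m_0^{-1}(\kappa+f_2^i)m_0=(y+\lambda_i)e$, and so
\begin{equation*}
m_0^{-1}v_i=e^{-1}(y+\lambda_i)^{-1}.
\end{equation*}
The $\lambda_i$ are distinct. By \eqref{dual}, $v_i^{-1}v_j\notin E$ for $i\neq j$, so the $v_i$ are pairwise non-proportional. Passing to the limit, we obtain
\begin{equation}\label{link}
ep=q\quad\text{for every non-zero lower left entry $e$ of a matrix from } K\cap M_2(E_1).
\end{equation}

Apply \eqref{link} to the matrices of Step 2. It gives $xp=q=exp$, so each of $t,tb,tc,ts$ fixes $q$. Hence $b$, $c$ and $s$ fix $q$. For the matrix of Step 1, \eqref{link} gives $sp=q$, so $p=q$. For the same matrix, \eqref{fix_p} says that $ys$ fixes $p$. Thus $b$, $c$ and $y$ fix $q$, and $q$ is a fixed point of $D^*$.
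\end{proof}

Finite generation yields the statement that motivated \cite{AKPR1}, and property (T) adds the last assertion below.

\begin{corollary}
Let $k$ be a prime field and $F_3$ the free group of rank $3$. The group algebra $kF_3$ has a quotient that is a skew field of infinite dimension over its center, in which every non-zero element is the image of an element of $F_3$. This skew field is finitely generated as a ring and has no non-trivial valuation.
\end{corollary}
\begin{proof}
Take $S=k$. The skew field $D$ contains a free algebra of rank $2$, so it satisfies no polynomial identity and has infinite dimension over its center. The value group of a valuation is an ordered quotient of $D^*$. A non-trivial finitely generated ordered group maps onto $\mathbb{Z}$, and a group with property (T) does not.
\end{proof}

Ershov and Jaikin-Zapirain \cite{EJ} proved that $\mathrm{EL}_n(R)$ has property (T) for every finitely generated ring $R$ and $n\geqslant3$. Over $D$ the general linear groups need no restriction on $n$.

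\begin{corollary}
For $D$ as in Theorem~\ref{main_theorem} and every $n\geqslant1$, the groups $\GL_n(D)$ and $D^n\rtimes\GL_n(D)$ have property \textup{(T)}.
\end{corollary}
\begin{proof}
The diagonal subgroup $(D^*)^n$ is bounded. Under it, all non-trivial elementary matrices with a given position are conjugate, and so are all non-trivial translations along a given axis. Hence these sets are bounded. By Gaussian elimination, each of the two groups is a product of finitely many bounded sets.
\end{proof}

In particular, $D\rtimes D^*$ is an infinite split sharply $2$-transitive group with property (T), in any prescribed characteristic. Non-split examples of characteristic $0$ were constructed by Andr\'e and Guirardel \cite{AG}.

\begin{remark}
The iteration uses the countability of $E$. Over an uncountable field, a division algebra that is finitely generated as an algebra must be algebraic \cite{Ami}, and our method says nothing about that case. We also do not know whether the multiplicative group of an infinite skew field can be finitely presented.
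\end{remark}

\end{document}
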